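\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\begin{document}

\title{Global minimizers of the Allen--Cahn equation asymptotic to minimizing cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and main results}

This paper concerns entire solutions of the Allen--Cahn equation
\begin{equation}\label{AC}
-\Delta u=f(u):=u-u^3\ \text{ in }\R^n,\qquad |u|\le1 .
\end{equation}
The basic example is $H(x_n)$, where $H(z)=\tanh(z/\sqrt2)$. A solution is a \emph{global minimizer} if no compactly supported perturbation lowers the energy
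\[
\cE(u)=\int e(u),\qquad e(u)=\tfrac12|\nabla u|^2+W(u),\qquad W(u)=\tfrac14(1-u^2)^2 .
\]
As in De Giorgi's conjecture, the guiding analogy is with minimal hypersurfaces. We call $E$ a \emph{blow-down} of $u$ if $u(R_k\,\cdot)\to 1_E-1_{\R^n\setminus E}$ in $L^1_{loc}$ for some $R_k\to\infty$. A blow-down of a nonconstant global minimizer is bounded by an area minimizing cone \cite{Mo}. Savin \cite{S} proved that global minimizers are one dimensional for $n\le7$. The monotone solutions of del Pino--Kowalczyk--Wei \cite{DKW} show that this fails for $n\ge9$.

The best understood singular cones are Lawson's cones $C_{i,j}=\partial E_{i,j}$, where $i,j\ge2$ and
\[
E_{i,j}=\{(x',x'')\in\R^i\times\R^j:\ (j-1)|x'|^2>(i-1)|x''|^2\}.
\]
They are minimizing exactly when $i+j\ge9$, or $i+j=8$ and $|i-j|\le2$. The cones $C_{m,m}$ are the Simons cones. Pacard and Wei \cite{PW} constructed solutions of \eqref{AC} asymptotic to minimizing cones. Using these as barriers, Liu, Wang and Wei \cite{LWW} obtained a family of $O(i)\times O(j)$ invariant global minimizers for each minimizing Lawson cone. (Their condition $|i-j|\le4$ also admits $C_{2,6}$, which must be left out because it is not minimizing.)

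For the Simons cones, Lee and Sarnataro \cite{LS} recently considered minimizers whose zero set is assumed to have the expansion found in \cite{LWW}. They proved that these are symmetric and are ordered by the leading coefficient. They also proved uniqueness when this coefficient is zero, so that the saddle solution of Cabr\'e--Terra \cite{CT} is a global minimizer. They left open whether uniqueness holds for every value of the coefficient, that is, whether the minimizers foliate $\R^n\times(-1,1)$.

We address three questions: which cones occur as blow-downs, which minimizers have a given blow-down, and whether they form a foliation.

Let $C=\partial E$ be a minimizing cone which is not a hyperplane and is \emph{regular}, that is, smooth away from $0$. Let $\nu$ be the outer normal of $E$ and $r=|x|$. The graph of a function $h$ on $C$ is $\Gamma(h)=\{x+h(x)\nu(x)\}$. The Jacobi operator is $J=\Delta_C+|A|^2$. Let $\varphi_1>0$ be the first eigenfunction of the Jacobi operator of the link. There are exponents $0<\alpha\le\beta$ with $\alpha+\beta=n-3$ such that $J(\psi\varphi_1)=J(\psi_f\varphi_1)=0$, where
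\[
\psi_f=r^{-\beta},\qquad \psi=r^{-\alpha}\ \text{ if }\alpha<\beta,\qquad \psi=r^{-\alpha}\log r\ \text{ if }\alpha=\beta .
\]
Following Hardt--Simon \cite{HS}, $C$ is \emph{strictly minimizing} if, for some $c>0$ and all $\varepsilon>0$, any competitor for $C\cap B_1$ which avoids $B_\varepsilon$ has area at least $|C\cap B_1|+c\varepsilon^{n-1}$. All minimizing Lawson cones have this property \cite{Law,Lin}. To our knowledge, no regular minimizing cone with $n\ge8$ is known to lack it; see \cite{FTW}.

\begin{theorem}\label{T1}
Let $C=\partial E\subset\R^n$ be any regular strictly minimizing cone other than a hyperplane. There is a function $h_0=O(r^{-1}\log r)$ on $C$ with the following property. For every $b\in\R$ there is a global minimizer $u_b$ with blow-down $E$ whose zero set, outside a ball, is the graph of
\begin{equation}\label{expansion}
h_0+b\,\psi\varphi_1+o(\psi).
\end{equation}
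Each $u_b$ is invariant under all orthogonal maps preserving $E$, and $u_b<u_{b'}$ for $b<b'$.
\end{theorem}

Neither symmetry nor strict stability is assumed. For a minimizing Lawson cone, let $\cM_b$ be the set of $O(i)\times O(j)$ invariant global minimizers with blow-down $E_{i,j}$ and expansion \eqref{expansion}. The next result is an Allen--Cahn counterpart of the theorems of Simon--Solomon \cite{SS} and Mazet \cite{Maz}. It assumes no rate of convergence, and not even uniqueness of the blow-down.

\begin{theorem}\label{T2}
Let $u$ be a global minimizer having $E_{i,j}$ as one of its blow-downs. Then a translate of $u$ belongs to $\cM_b$ for some $b\in\R$. Any two distinct elements of $\bigcup_b\cM_b$ are strictly ordered, and $\cM_b=\{u_b\}$ for all but countably many $b$.
\end{theorem}

Finally, we answer the question of Lee and Sarnataro in all large dimensions.

\begin{theorem}\label{T3}
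There is $m_0$ such that for $i=j=m\ge m_0$ we have $\cM_b=\{u_b\}$ for every $b$. The map $b\mapsto u_b$ is continuous in $C^2_{loc}$, and $u_b\to\pm1$ as $b\to\pm\infty$. Thus the graphs of the $u_b$ foliate $\R^{2m}\times(-1,1)$, and the global minimizers with blow-down $E_{m,m}$ are exactly the translates of the $u_b$.
\end{theorem}

We do not prove Theorem \ref{T3} for $4\le m<m_0$ or for $i\ne j$, and we have not computed $m_0$. Nor do we treat cones which are not strictly minimizing or have non-isolated singularities.

Theorem \ref{T1} follows the scheme of \cite{LWW}: minimize on large domains and trap the minimizers between sliding barriers. On a general cone the diffuse interface is displaced by an amount of order $r^{-1}$, which exceeds the gap between the barriers. We therefore build the barriers from an inner expansion of high order, as in \cite{dMS}, around strictly mean convex modifications of the Hardt--Simon leaves. These play the part of the subcalibrations in \cite{DM,Niu}.

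For Theorem \ref{T2} we count the Jacobi fields of $u$ generated by Killing fields according to their growth, in the spirit of \cite{Si,CM}. We then use the stress--energy tensor, as in \cite{LS}. The main new point in Theorem \ref{T3} is a Hardy inequality for the linearized operator which holds along the whole family. It uses the derivatives of $u$ in the two radial variables, as did Cabr\'e's supersolution \cite{Ca}, together with a correction tangent to the level sets.

\section{Solutions on bounded domains and their limits}

We first record a form of the usual exchange of minimum and maximum; compare \cite{LS}.

\begin{lemma}\label{comp}
Let $u,v$ be global minimizers and $\phi=u-v$. If $\phi^+\le C/r$ and $R^{-2}\int_{B_{2R}\setminus B_R}(\phi^+)^2\to0$, then $u<v$, $u>v$ or $u\equiv v$.
\end{lemma}

\begin{proof}
Let $\eta$ be a standard cutoff between $B_R$ and $B_{2R}$. Testing $\Delta\phi=(u^2+uv+v^2-1)\phi$ with $\eta(1-\eta)\phi^+$ gives
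\begin{multline*}
[\cE(u-\eta\phi^+)-\cE(u)]+[\cE(v+\eta\phi^+)-\cE(v)]\\
=\int(\phi^+)^2|\nabla\eta|^2+\tfrac12\int\eta^2(1-\eta)^2(\phi^+)^4\longrightarrow0 .
\end{multline*}
Both brackets are nonnegative, so the first tends to $0$. Since $u-\eta\phi^+=\min(u,v)$ in $B_R$, it follows that $\min(u,v)$ is a global minimizer, hence a solution. The strong maximum principle concludes the proof.
\end{proof}

In the rest of this section $C$ is as in Theorem \ref{T1}, and $N=n+2$.

\subsection{Approximate solutions}

For a hypersurface $\Gamma=\partial\Omega$ with outer normal $\nu$, put $A=\nabla\nu$ and $\sH=\operatorname{tr}A$. Let $d$ be the signed distance, positive in $\Omega$. Let $\ell=(\lambda^2+r^2)^{1/2}$ with $\lambda\ge0$. We call $\Gamma$ \emph{admissible} in a region if there $|\nabla^jA|\le C_j\ell^{-1-j}$ and Fermi coordinates are defined for $|d|\le c\ell$. An \emph{invariant of weight $k$} is a universal linear combination of complete contractions of tensors $\nabla^{j_1}A\otimes\dots\otimes\nabla^{j_l}A$ with $\sum(j_i+1)=k$.

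\begin{lemma}\label{approx}
There are invariants $P_k$ of weight $k$ such that, with $\cH=\sH+\sum_{k=3}^{N-1}P_k$, the following holds where $\ell$ is large. To each admissible $\Gamma$ corresponds a function $u_\Gamma=(1+O(\ell^{-1}))H(d)$, with $|u_\Gamma|\le1$ and $u_\Gamma=\sgn d$ for $|d|\ge2\log^2\ell$, such that:
\begin{itemize}
\item[(a)] $\Delta u_\Gamma+f(u_\Gamma)=-\chi\,\cH H'(d)+O(\ell^{-N})$, where $0\le\chi\le1$ and $\chi=1$ for $|d|\le\log^2\ell$.
\item[(b)] Suppose $\ell$ is comparable to $r$, the graphs $\Gamma(h+\theta k)$, $0\le\theta\le1$, are admissible with small slope, $k>0$, and $|\nabla^jk|\le C_jr^{-j}k$. Then $u_{\Gamma(h)}\le u_{\Gamma(h+k)}$.
\item[(c)] Replacing $\ell$ by a comparable weight changes $u_\Gamma$ by $O(\ell^{-N})$.
\end{itemize}
\end{lemma}

\begin{proof}
In Fermi coordinates,
\[
\Delta=\partial_d^2-\sum_{k\ge1}d^{k-1}(\operatorname{tr}A^k)\,\partial_d+\Delta_{\Gamma_d}.
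\]
The coefficient of $d^k$ in the Taylor expansion of $\Delta_{\Gamma_d}$ raises the weight of an invariant by $k+2$.

Let $\mathcal S$ be the space of functions of $d$ each of whose derivatives, of order zero included, is bounded by a polynomial times $H'$. If $g\in\mathcal S$ and $\int gH'=0$, then
\[
\vartheta(d)=H'(d)\int_0^d H'(\tau)^{-2}\int_{-\infty}^\tau gH'\,d\tau
\]
belongs to $\mathcal S$, vanishes at $0$, and solves $\vartheta''+f'(H)\vartheta=g$.

We look for $v=H(d)+\sum_{k=2}^{N-1}v_k$, where $v_k$ is a finite sum of invariants of weight $k$ times elements of $\mathcal S$ vanishing at $0$. The part of weight one in $\Delta v+f(v)$ is $-\sH H'$. The part of weight $k\ge2$ is $\partial_d^2v_k+f'(H)v_k+R_k$, where $R_k$ is determined by the earlier terms and is a sum of invariants of weight $k$ times elements of $\mathcal S$. Put $P_k=-\int R_kH'/\int H'^2$ and choose $v_k$ so that this part equals $-P_kH'$. Since $R_2=-|A|^2dH'$ is odd, $P_2=0$. For $|d|\le2\log^2\ell$ we obtain
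\[
\Delta v+f(v)=-\cH H'+O(\ell^{-N}),\qquad |v-H|\le \ell^{-1}\min(|d|,1)H' .
\]
Set $u_\Gamma=\chi v+(1-\chi)\sgn d$, where $\chi$ is a nonincreasing cutoff in $|d|/\log^2\ell$. The cutoff errors decay faster than any power of $\ell$. This gives (a) and (c).

For (b), differentiate in $\theta$ at a fixed point. Then $\partial_\theta d$ is the normal velocity at the foot point, which is comparable to $k$. An invariant of weight $j$ at the foot point changes at the rate $O(r^{-j-1}k)$. Hence $\partial_\theta v=(1+o(1))H'\partial_\theta d>0$ on the support of $\chi$. The remaining term $(v-\sgn d)\,\partial_\theta\chi$ is also nonnegative.
\end{proof}

Let $S^\mu$ denote the functions on an exterior part of $C$ with $|\nabla^jh|\le C_jr^{\mu-j}$ for all $j$. Write $\sH[h]$ and $\cH[h]$ for the values on $\Gamma(h)$, and put $|k|_*=\sum_{j\le N}r^j|\nabla^jk|$. Suppose $h\in S^0$, $|k|_*\le Cr$, and the slopes are small. Scaling and $\sH[0]=0$ give
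\begin{equation}\label{lin}
\cH[h+k]=\cH[h]+\sH[k]+O(r^{-3}|k|_*),\qquad \sH[k]=-Jk+O(r^{-3}|k|_*^2),
\end{equation}
with corresponding bounds for derivatives.

\begin{lemma}\label{formal}
For each $b$ there is $h_b$, invariant under the orthogonal symmetries of $E$, such that $\cH[h_b]\in S^{-N}$, $h_0=O(r^{-1}\log r)$, $h_b\in S^0$, and $h_b-h_0-b\psi\varphi_1\in S^{-\alpha-1/2}$.
\end{lemma}

\begin{proof}
If $\mu$ is not an indicial root, then $Jk=g\in S^{\mu-2}$ has a solution $k\in S^\mu$ \cite{CHS}. The roots are discrete, so for every $\mu$ there is a solution in $S^{\mu+1/4}$. By averaging, it can be taken invariant if $g$ is.

Suppose $h\in S^0$ and $\cH[h]\in S^{\mu-2}$ with $\mu\le-1/4$. Solve $Jk=\cH[h]$. By \eqref{lin}, $\cH[h+k]\in S^{\mu-2-3/4}$. Finitely many such steps bring the error into $S^{-N}$.

For $h_0$, start from $\cH[0]\in P_3+S^{-4}$. As $P_3$ is homogeneous of degree $-3$, the first correction can be taken of the form $r^{-1}(\vartheta_1+\vartheta_2\log r)$ with $\vartheta_1,\vartheta_2$ functions on the link. The later corrections are smaller. For $h_b$, start from $h_0+b\psi\varphi_1$, whose error lies in $S^{-\alpha-3+1/4}$.
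\end{proof}

\subsection{Barriers}

We use the following result of Hardt and Simon \cite[(1.9), Theorems 2.1 and 3.2]{HS}. There is a smooth star-shaped domain containing $\overline E$ whose boundary $\Sigma$ is minimizing. Outside a ball, $\Sigma$ is the graph of a function
\[
h_\Sigma\in(c_1\psi+c_2\psi_f)\varphi_1+S^{-\alpha-\varepsilon},\qquad\varepsilon>0,
\]
and $c_1>0$ because $C$ is strictly minimizing. The higher derivative bounds come from Schauder estimates. The same holds on the other side of $C$.

Put $\tau=\psi/\psi_f$. Fix $\theta\in(0,1)$ with $(1-\theta)(\beta-\alpha)<\min(\varepsilon,1/2)$, and set $\psi_*=\psi_f\tau^\theta$. Thus $r^{-\beta}\le\psi_*=o(\psi)$ at infinity.

\begin{lemma}\label{surface}
There is a smooth domain containing $\overline E$ whose boundary $\Sigma^+$ has $\sH>0$ and, for $r\ge R_1$, is the graph of a function $k$ of small slope with
\[
k\ge c\psi_*,\qquad|\nabla^jk|\le C_jr^{-j}\psi_*,\qquad \sH[k]\ge c\psi_*(r\log r)^{-2}.
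\]
\end{lemma}

\begin{proof}
Choose a smooth function $F$ which vanishes on $[0,1]$, such that $F''>0$ on $(1,\infty)$, $F''$ is increasing near $1$, $\int F''=1$, and $F''(\xi)=c\xi^{\theta-2}$ for large $\xi$. For $\xi\ge1$,
\[
\xi-F(\xi)\ge c\xi^\theta,\qquad F+\xi F'+\xi^2F''\le C\xi^{1-\theta}\cdot\xi^2F'' .
\]
Let $\tau_1$ be large, $\xi=\tau/\tau_1$, $v=-c_1\varphi_1\psi_f\tau_1F(\xi)$, and $k=h_\Sigma+v$. Since $\psi_f\varphi_1$ and $\tau\psi_f\varphi_1$ are Jacobi fields,
\[
-Jv=c_1\varphi_1\psi_f\tau_1(\tau'/\tau)^2\xi^2F''(\xi),\qquad \tau'/\tau\ge c\,(r\log r)^{-1}.
\]
Also $\sH[k]+Jv=O\big(r^{-3}\psi\,\psi_f\tau_1(F+\xi F'+\xi^2F'')\big)$. The ratio of this error to $-Jv$ is $O(r^{-1}\psi\,\tau^{1-\theta}\log^2r)$, which is small for $\tau\ge\tau_1$. Hence $\sH[k]\ge-\frac12Jv>0$ for $\tau>\tau_1$. Moreover
\[
k=c_1\varphi_1\psi_f\tau_1(\xi-F(\xi))+O(\psi_f+r^{-\alpha-\varepsilon}),
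\]
so $k>0$ for $\tau\ge\tau_1$, and the stated bounds hold at infinity.

The mean curvature of the resulting surface vanishes only on a compact part of $\Sigma$. Since $\Sigma$ carries the positive Jacobi field $x\cdot\nu$, we can solve $J_\Sigma\zeta=-1$ on a larger bounded domain. Cut $\zeta$ off where $\sH>0$, and move the surface by a small multiple of it. This makes $\sH$ positive everywhere.
\end{proof}

Fix $b$, and let $g=u_{\Gamma(h_b)}$, defined for large $r$ with $\ell=r$. For large $\lambda$, the surface $\lambda\Sigma^+$ is the graph of $k_\lambda=\lambda k(\cdot/\lambda)$ over $r\ge\lambda R_1$. Define $\Gamma_\lambda^+$ by adding $\chi_0(r/\lambda)h_b$ to $k_\lambda$, where $\chi_0$ goes from $0$ at $R_1$ to $1$ at $2R_1$. These surfaces are uniformly admissible for $\ell=(\lambda^2+r^2)^{1/2}$. Define $\Gamma_\lambda^-$ in the same way from the other side of $C$, and put
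\[
w_\lambda^\pm=u_{\Gamma_\lambda^\pm}\pm\ell^{-n-1}.
\]

\begin{lemma}\label{barrier}
There is $\lambda_0$ such that for $\lambda\ge\lambda_0$ we have $\pm(\Delta w_\lambda^\pm+f(w_\lambda^\pm))<0$ in $\R^n$. Moreover, if $R$ is large, then $w_\lambda^-<g<w_\lambda^+$ on $\partial B_R$ for all $\lambda\ge\lambda_0$.
\end{lemma}

\begin{proof}
We treat $w_\lambda^+$. On the part of $\Gamma_\lambda^+$ with $r\le3\lambda R_1$ we have $\cH\ge c/\lambda-C/\lambda^2$. For $r\ge2\lambda R_1$, \eqref{lin} and Lemma \ref{surface} give
\[
\cH\ge\lambda\psi_*(r/\lambda)\Big(\frac{c}{r^2\log^2(r/\lambda)}-\frac C{r^3}\Big)-Cr^{-N}.
\]
As $\beta<n-3$, we get $\cH\ge\ell^{-n}$ everywhere when $\lambda$ is large.

Fix $T$ with $H(T)>0.95$. Where $|d|\le T$, Lemma \ref{approx}(a) gives $\Delta w_\lambda^++f(w_\lambda^+)\le-c\ell^{-n}+C\ell^{-n-1}$. Where $|d|\ge T$ we have $f'\le-1$, and the same expression is at most $-\ell^{-n-1}+C\ell^{-n-2}$. Both bounds are negative.

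If $R\ge4\lambda R_1$, then $\Gamma^+_\lambda=\Gamma(h_b+k_\lambda)$ near $\partial B_R$. Lemma \ref{approx}(b) and (c) give $u_{\Gamma_\lambda^+}\ge g-C\ell^{-N}$ there. If $R\le4\lambda R_1$, then $\overline E\cap B_{2R}$ has distance at least $c\lambda$ from $\Gamma_\lambda^+$. So at each point of $\partial B_R$ either $g=-1$ or $u_{\Gamma_\lambda^+}=1$. In both cases $w_\lambda^+>g$.
\end{proof}

\subsection{Minimizing arguments}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $v_R$ minimize $\cE$ in $B_R$ with boundary values $g$. Then $|v_R|\le1$. Two minimizers with the same boundary values are ordered, because their minimum is again a minimizer. If $\gamma$ is an orthogonal symmetry of $E$, then $v_R\circ\gamma$ and $v_R$ are ordered and have the same integral, so they coincide.

For very large $\lambda$ we have $w_\lambda^+>1$ on $\overline{B_R}$. Decrease $\lambda$ to $\lambda_0$. By Lemma \ref{barrier}, $w_\lambda^+$ cannot touch $v_R$ on the boundary or in the interior. The same applies to $w^-_\lambda$. A subsequence of $v_R$ therefore converges to an invariant global minimizer $u_b$ with
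\begin{equation}\label{trap}
w_{\lambda_0}^-\le u_b\le w_{\lambda_0}^+ .
\end{equation}
In particular $u_b-H(d_C)\to0$ uniformly at infinity, where $d_C$ is the signed distance to $C$. By elliptic estimates the convergence is $C^1$ near $C$. Thus the zero set is a graph outside a ball. By \eqref{trap} its height is $h_b+O(\psi_*)$, which gives \eqref{expansion}.

Let $b<b'$. At infinity, the lower barrier surface for $b'$ and the upper barrier surface for $b$ differ in height by $(b'-b)\psi\varphi_1$ plus terms of lower order, derivatives included. Lemma \ref{approx}(b), (c) and \eqref{trap} give $u_b\le u_{b'}+Cr^{-n-1}$. By Lemma \ref{comp} and \eqref{expansion}, $u_b<u_{b'}$.
\end{proof}

\section{Global minimizers asymptotic to Lawson's cones}

In this section $u$ is a global minimizer with a blow-down $E=E_{i,j}$, and $C=C_{i,j}$. We write
\[
L=\Delta+1-3u^2,\qquad Q(\phi)=-\int\phi L\phi\ge0,\qquad \sigma=\int_\R H'^2 .
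\]

Here $\varphi_1\equiv1$, $\alpha\beta=n-2$ and $1<\alpha<\beta$. Jacobi fields on $C\setminus\{0\}$ are expanded in homogeneous ones. Their degrees $\gamma$, the indicial roots, solve $\gamma(\gamma+n-3)+n-2=\mu$, where $\mu$ is a Laplace eigenvalue of the link. The first eigenvalues are $0$, $n-2$ and $2(n-2)$. So for small $\varepsilon$ the roots in $(-\beta,1+\varepsilon]$ are
\begin{equation}\label{roots}
-\alpha,\ \ 0,\ \ 1,\qquad\text{with multiplicities}\qquad 1,\ \ n,\ \ ij .
\end{equation}
The fields of degree one come from rotations. By regularity theory and the implicit function theorem, every minimizing cone close to $C$ is a rotation of $C$. The set of blow-downs of $u$ is connected, so \emph{every blow-down is a rotation of $E$}.

We use the following standard facts.
\begin{itemize}
\item[(F1)] $\int_{B_R}e(u)\le CR^{n-1}$, and the convergence to a blow-down is locally uniform off the cone \cite{CC}. Also $\sqrt2|\nabla u|\le1-u^2\le Ce^{-c\operatorname{dist}(x,\{u=0\})}$; the first inequality is Modica's \cite{Mo2}.
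\item[(F2)] Suppose $u(R_k\cdot)$ converges to a blow-down with outer normal $\nu$, that $u(x_k)=0$, and that $x_k/R_k\to\bar x\neq0$. Then $u(x_k+x)\to H(-\nu(\bar x)\cdot x)$ in $C^2_{loc}$. This follows by iterating Savin's improvement of flatness \cite{S} from scale $R_k$; see also \cite{W}.
\item[(F3)] If $\phi$ is bounded and $\Delta\phi=V\phi$ with $V\ge1$ in an open set $U$, then $\phi^\pm(x)\le C\sup_{x_1\in\partial U}e^{-c|x-x_1|}\phi^\pm(x_1)$.
\end{itemize}
In the setting of (F2), let $\mathbf e\cdot\nu(\bar x)<0$. Then on $B_{\delta R_k}(R_k\bar x)$, for small $\delta$ and large $k$, (F2) and (F3) give
\begin{equation}\label{mono}
\partial_{\mathbf e}u\ge c\ \text{ on }\{|u|\le0.9\},\qquad \partial_{\mathbf e}u\ge-Ce^{-cR_k}\ \text{ everywhere}.
\end{equation}

\subsection{Jacobi fields and $O(i)\times O(j)$ symmetry}

Put $\|\phi\|_R^2=R^{1-n}\int_{B_{2R}\setminus B_R}\phi^2$ and $\varpi=(1-u^2)/\sqrt2$.

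\begin{lemma}\label{limit}
Let $u(R_k\cdot)$ converge to a blow-down with boundary $C'$. Let $L\phi_k=0$, and suppose $\|\phi_k\|_{\rho R_k}$ is bounded in $k$ for each $\rho>0$. Then there is a Jacobi field $h$ on $C'\setminus\{0\}$ such that, along a subsequence,
\[
\|\phi_k-h(x/R_k)\varpi\|_{\rho R_k}\to0\quad\text{for all }\rho>0.
\]
Here $h$ is extended continuously off $C'$.
\end{lemma}

\begin{proof}
We drop the index $k$. Below, $\eta$ is a function of $x/R$ with compact support away from $0$.

By (F1) there is a logarithmic cutoff $\chi(u)$ which is $0$ for $|u|\le0.9$ and $1$ for $|u|\ge1-\delta$, with $|\nabla\chi(u)|\le C/|\log\delta|$. Testing $L\phi=0$ with $\chi^2\eta^2\phi$ gives
\[
R^{1-n}\int_{\{|u|\ge1-\delta\}}\eta^2\phi^2\le C|\log\delta|^{-2}+CR^{-2}.
\]
So it suffices to prove convergence on $\{|u|\le1-\delta\}$, for each $\delta$, near each point $R\bar x$ with $\bar x\in C'\setminus\{0\}$.

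Take $\mathbf e=-\nu(\bar x)$, $\epsilon=e^{-\sqrt R}$ and $w=\partial_{\mathbf e}u+\epsilon$. By \eqref{mono}, $w>0$ and $Lw=\epsilon(1-3u^2)\le C\epsilon w$. For $\zeta=\phi/w$ we get
\[
\int w^2|\nabla(\eta\zeta)|^2=\int\phi^2|\nabla\eta|^2+\int\frac{Lw}{w}\eta^2\phi^2\le CR^{n-3}.
\]
By (F2), the level sets in $\{|u|\le1-\delta\}$ are graphs in the direction $\mathbf e$, and after rescaling they converge to $C'$ in $C^1$. Use the coordinates $(X,u)$, where $X$ is the projection of $x/R$ on $\mathbf e^\perp$. In these coordinates $\zeta$ is bounded in $H^1$ and $\partial_u\zeta\to0$ in $L^2$. A subsequence converges, strongly in $L^2$ and weakly in $H^1$, to a function $\zeta_\infty(X)$. This is the stated convergence, with $h=-\zeta_\infty\,\nu\cdot\mathbf e$.

Now test $\dv(w^2\nabla\zeta)=-\phi Lw$ with a function $\eta$ whose normal derivative on $C'$ vanishes, and multiply by $R^{3-n}$. The right side tends to $0$. By the Cauchy--Schwarz inequality and (F1), the contribution of $\{|u|\ge1-\delta\}$ to the left side is small with $\delta$. On the remaining set $\nabla\eta$ is asymptotically tangent to the level sets. In the limit,
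\[
\sigma\int_{C'}(\nu\cdot\mathbf e)^2\,\nabla\zeta_\infty\cdot\nabla\eta=0 .
\]
Since $J(\nu\cdot\mathbf e)=0$, this says that $Jh=0$.
\end{proof}

\begin{lemma}\label{growth}
Suppose $\gamma_0<\gamma_1$ are not indicial roots. Let $\mathcal V$ be a finite dimensional space of solutions of $L\phi=0$ such that each $\phi\in\mathcal V\setminus\{0\}$ satisfies $\|\phi\|_R=O(R^{\gamma_1})$ but not $\|\phi\|_R=O(R^{\gamma_0})$. Let $R_k$ be as in Lemma \ref{limit} and $\phi_k\in\mathcal V\setminus\{0\}$. Then suitable multiples of $\phi_k$ subconverge, in the sense of that lemma, to a nonzero sum of homogeneous Jacobi fields with degrees in $(\gamma_0,\gamma_1)$.
\end{lemma}

\begin{proof}
Put $F_\gamma(R)=R^{-\gamma}\|\phi\|_R$. If $\gamma$ is not a root, there are $R_0\ge\Lambda>1$ such that every entire solution of $L\phi=0$ satisfies
\begin{equation}\label{three}
F_\gamma(R)\le\tfrac12\sup_{[R/\Lambda,\Lambda R]}F_\gamma\qquad\text{for }R\ge R_0 .
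\end{equation}
Otherwise Lemma \ref{limit} would produce a nonzero Jacobi field whose mean square on the annulus of radius $\rho$ is at most $C\rho^{2\gamma}$ for all $\rho>0$. The expansion in homogeneous fields excludes this.

By compactness of the unit sphere of $\mathcal V$, for large $k$ we have $\max_{[1,R_k]}F_{\gamma_0}>\max_{[1,R_0]}F_{\gamma_0}$ on all of $\mathcal V\setminus\{0\}$. By \eqref{three}, the first maximum is attained in $[R_k/\Lambda,R_k]$. Since $F_{\gamma_1}$ is bounded, \eqref{three} also gives $\sup_{[R_k,\infty)}F_{\gamma_1}\le\sup_{[R_k/\Lambda,R_k]}F_{\gamma_1}$.

We can therefore normalize $\phi_k$ so that
\[
\|\phi_k\|_{\rho R_k}\le\rho^{\gamma_0}\ \ (R_k^{-1}\le\rho\le1),\qquad\|\phi_k\|_{\rho R_k}\le C\rho^{\gamma_1}\ \ (\rho\ge1),
\]
with equality in the first bound for some $\rho\in[1/\Lambda,1]$. The limit given by Lemma \ref{limit} is nonzero, and these bounds restrict its degrees as claimed.
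\end{proof}

\begin{proposition}\label{sym}
A translate of $u$ is $O(i)\times O(j)$ invariant.
\end{proposition}

\begin{proof}
Fix $R_k$ with blow-down $E$. For a Killing field $K$ of $\R^n$, the function $\phi_K=K\cdot\nabla u$ solves $L\phi_K=0$, and $\|\phi_K\|_R=O(R)$. Let $\mathfrak h$ be the space of those $K$ with $\|\phi_K\|_R=O(R^{-1/2})$.

Suppose $\mathfrak h$ has codimension larger than $n+ij$. Let $h_1,\dots,h_{n+ij}$ be a basis of the Jacobi fields of degrees $0$ and $1$, and let $\eta\ge0$ be a nonzero radial function supported in an annulus. In a complement of $\mathfrak h$, choose $K_k\neq0$ with $\phi_{K_k}$ orthogonal to all the functions $(\eta h_l)(x/R_k)\varpi$. Apply Lemma \ref{growth} with $(\gamma_0,\gamma_1)=(-\frac12,1+\varepsilon)$. By \eqref{roots}, the limit is a nonzero combination of the $h_l$ which is orthogonal to every $\eta h_l$. This is impossible. Hence
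\begin{equation}\label{dim}
\dim\mathfrak h\ge\tfrac12n(n+1)-n-ij=\dim\big(SO(i)\times SO(j)\big).
\end{equation}

We next show that $\phi_K=0$ for $K\in\mathfrak h$. After moving the origin, $K=Bx+v$ with $B$ skew and $Bv=0$. Since $\phi_K/R_k$ converges to $-Bx\cdot\nu$ in the sense of Lemma \ref{limit}, the rotations $e^{tB}$ preserve $C$. If $\eta$ is invariant under these rotations, then $\eta\varpi\,Bx\cdot\nabla u$ is a divergence, so
\begin{equation}\label{mean}
\int\eta(x/R)\,\varpi\,\phi_K=\int\eta(x/R)\,\varpi\,v\cdot\nabla u .
\end{equation}
Dividing by $R^{n-1}$ and taking $R=R_k\to\infty$ gives $\int_C\eta\,v\cdot\nu=0$. The function $v\cdot\nu$ is itself invariant, so it vanishes. As $C$ has an isolated singularity, $v=0$. Thus the left side of \eqref{mean} is zero for all radial $\eta$.

Fix $\gamma_0\in(-\beta,-\frac{n-3}2)$. If $\|\phi_K\|_R$ were not $O(R^{\gamma_0})$, Lemma \ref{growth} with $\gamma_1=-\frac12$ would give a limit $cr^{-\alpha}$ with $c\ne0$. This contradicts \eqref{mean}. Hence, for a standard cutoff $\eta_R$,
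\[
Q(\eta_R\phi_K^+)=\int(\phi_K^+)^2|\nabla\eta_R|^2=O(R^{n-3+2\gamma_0})\to0 .
\]
Since $Q\ge0$, the Cauchy--Schwarz inequality for $Q$ gives $L\phi_K^+=0$. So $\phi_K$ does not change sign, and \eqref{mean} forces $\phi_K=0$.

Let $G$ be the identity component of the isometry group of $u$. Its Lie algebra contains $\mathfrak h$. The linear parts of its elements preserve $E$. It contains no translation other than the identity, since $C$ is not invariant along a line. By \eqref{dim}, taking linear parts is an isomorphism of $G$ onto $SO(i)\times SO(j)$. Hence $G$ is compact and has a fixed point, which we take as origin. The orbits of $SO(i)\times SO(j)$ are those of $O(i)\times O(j)$.
\end{proof}

\subsection{Asymptotic analysis of the symmetric solutions}

From now on $u$ depends only on $s=|x'|$ and $t=|x''|$. Its blow-downs are invariant rotations of $E$ and form a connected set, so $E$ is the only one. Let $(y,z)$ be orthonormal coordinates in the $s$-$t$ plane, with $y$ along $C$ and $z>0$ in $E$. Let $\omega$ be the multiple of $s^{i-1}t^{j-1}$ with $\omega(y,0)=y^{n-2}$. In a narrow sector $|z|\le\kappa y$,
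\[
\frac{\omega_y}\omega=\frac{n-2}y+O\Big(\frac{z^2}{y^3}\Big),\qquad \frac{\omega_z}\omega=-\frac{(n-2)z}{y^2}+O\Big(\frac{z^2}{y^3}\Big).
\]
The stress--energy tensor $T=\nabla u\otimes\nabla u-e(u)I$ satisfies $\operatorname{div}_{y,z}(\omega T)=-e(u)\nabla\omega$. Define
\[
M(y)=y^{2-n}\int\omega z\,(e(u)-u_y^2)\,dz,\qquad F(y)=y^{3-n}\int\omega\,u_yu_z\,dz ,
\]
with integrals over $|z|\le\kappa y$. Integrate the $z$ component of the conservation law, and $z$ times its $y$ component. This gives
\begin{equation}\label{ODE}
yM'=-F+\mathcal R_1,\qquad yF'=(n-2)M-(n-3)F+\mathcal R_2 .
\end{equation}
Up to exponentially small boundary terms at $z=\pm\kappa y$,
\[
\mathcal R_l=\int(\rho_l\,e(u)+\tilde\rho_l\,u_y^2)\,dz,\qquad|\rho_l|\le Cz^2/y,\qquad|\tilde\rho_l|\le C|z|,
\]
where $\rho_l,\tilde\rho_l$ do not depend on $u$. The matrix of \eqref{ODE} has eigenvalues $-\alpha$ and $-\beta$.

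By (F1) and (F2), the zero set at infinity is a graph $z=\xi(y)$ with $\xi=o(y)$. Moreover $M=(\sigma+o(1))\xi+o(1)$ and $\mathcal R_l=o(1)(1+|\xi|)$. Since both eigenvalues are negative, $M\to0$. Hence $\xi\to0$, and $u-H(z)\to0$ uniformly at infinity.

\begin{proposition}\label{diff}
Let $u,v$ be invariant global minimizers with blow-down $E$. There is a constant $c_*$ such that
\[
u-v=c_*y^{-\alpha}H'(z)+o(r^{-\alpha}).
\]
If $c_*=0$, then $|u-v|\le C_\gamma r^{-\gamma}e^{-c|z|}$ for every $\gamma<\beta$.
\end{proposition}

\begin{proof}
Let $\phi=u-v$ and $D(R)=\sup_{r\ge R}|\phi|$. Let $\hat M,\hat F$ be the differences of the quantities $M,F$ for $u$ and $v$. By (F1) and interior estimates, $|\hat M(y)|\le CD(y/2)$, and $(\hat M,\hat F)$ solves \eqref{ODE} with errors bounded by $\epsilon(y)D(y/2)$, where
\[
\epsilon(y)=C/y+C\int|z|(|u_y|+|v_y|)\,dz\to0 .
\]
We claim that, uniformly at infinity,
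\begin{equation}\label{proj}
\phi=-\sigma^{-1}\hat M(y)H'(z)+o(1)D(y/2).
\end{equation}
Divide $\phi$ by $D(y_k/2)$ and translate to points $x_k\to\infty$. If $|z_k|\to\infty$, the limit is a bounded solution of $\Delta\phi=2\phi$, so it is zero. If $z_k$ is bounded, the limit is a bounded solution of $\phi_{yy}+\phi_{zz}+f'(H(z))\phi=0$. It is then $c_0H'(z)$ for some $c_0$, by the nondegeneracy of $H$ (see \cite{DKW}). The normalized $\hat M(y_k)$ tends to $c_0\int z(H'^2)'\,dz=-c_0\sigma$. This proves \eqref{proj}.

By the first equation of \eqref{ODE} and the mean value theorem, $|\hat F|\le CD(R/2)$ at some point of $[R,2R]$. Variation of parameters gives
\[
|\hat M(y)|\le\big(C(y/R)^{-\alpha}+o(1)\big)D(R/2)\qquad(y\ge2R),
\]
where $o(1)\to0$ as $R\to\infty$. Since $y$ and $r$ are comparable, \eqref{proj} gives $D(\Lambda R)\le(C\Lambda^{-\alpha}+o(1))D(R/2)$ for each large fixed $\Lambda$. Thus $D=O(R^{-\gamma})$ for all $\gamma<\alpha$.

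Apply this with one of the two solutions equal to $u_0$ from Theorem \ref{T1}. By \eqref{trap}, every invariant minimizer with blow-down $E$ is $H(z)+O(r^{-1/2})$. Interior estimates and (F1) then give $\epsilon(y)=O(y^{-1/4})$.

Consequently, if $D=O(R^{-\gamma})$ with $\gamma>\alpha-\frac14$, then
\[
\hat M=-\sigma c_*y^{-\alpha}+O(y^{-\gamma'})\qquad\text{for all }\gamma'<\min(\gamma+\tfrac14,\beta).
\]
With \eqref{proj}, this first gives $D=O(R^{-\alpha})$ and then the expansion. If $c_*=0$, it gives $D=O(R^{-\gamma'})$, and iteration reaches every exponent below $\beta$. The factor $e^{-c|z|}$ comes from (F3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Proposition \ref{sym} we may assume that $u$ is invariant. Proposition \ref{diff} with $v=u_0$ shows that $u\in\cM_b$ with $b=c_*$.

Now let $u,v$ be any two elements of $\bigcup_b\cM_b$. If $c_*<0$, then $u<v$ on every strip $|z|\le T$ outside a ball. By (F3), $(u-v)^+$ decays exponentially, and Lemma \ref{comp} gives $u<v$. The case $c_*>0$ is symmetric. If $c_*=0$, take $\gamma\in(\frac{n-3}2,\beta)$ in Proposition \ref{diff}; then Lemma \ref{comp} applies again.

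The intervals spanned by $\{u(0):u\in\cM_b\}$ have disjoint interiors for different $b$. So only countably many of them contain more than one point.
\end{proof}

\section{The foliation associated with Simons' cone}

Let $i=j=m$ and $a=m-1$, so that $y=(s+t)/\sqrt2$ and $z=(s-t)/\sqrt2$. For a function $v(s,t)$ put $v^*(s,t)=v(t,s)$, $v_e=(v+v^*)/2$, $v_o=(v-v^*)/2$ and $\bar v=-v^*$. Write $p=u_s$ and $q=-u_t$. For a solution,
\begin{equation}\label{pq}
Lp=ap/s^2,\qquad Lq=aq/t^2,\qquad p_t=-q_s .
\end{equation}
Let $\cK$ be the convex set of Lipschitz functions $u(s,t)$ with $|u|\le1$ such that
\[
u_e\le0,\qquad p,q\ge0,\qquad\text{and}\qquad(p+q)_o,\ (p-q)_e,\ (p-q)_o\ge0\ \text{ in }E .
\]
Every $u\in\cK$ has $u_o\ge0$ in $E$. In particular,
\begin{equation}\label{signs}
u\le0\ \text{ for }s\le t,\qquad q\le p\ \text{ for }s\ge t .
\end{equation}
Sign conditions of this kind on the even and odd parts were found in \cite{LS} for $b=0$.

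\subsection{Monotonicity properties}

Define $\cT u=(2-\Delta)^{-1}(3u-u^3)$. This map preserves the order among functions with $|u|\le1$, and its fixed points are the solutions of \eqref{AC}.

\begin{lemma}\label{cone}
We have $\cT\cK\subset\cK$. If $u\in\cM_b$, then $u\in\cK$ or $\bar u\in\cK$.
\end{lemma}

\begin{proof}
Put $A_\pm=\frac a2(t^{-2}\pm s^{-2})$, so that $0\le A_-\le A_+$ in $E$. Consider Lipschitz functions $p,q\ge0$ with
\[
(-\Delta-V+a/s^2)p=f_1,\qquad(-\Delta-V+a/t^2)q=f_2 .
\]
Assume that $V$ is bounded, and that $V_o$, $(f_1+f_2)_o$, $(f_1-f_2)_e$ and $(f_1-f_2)_o$ are nonnegative in $E$. Then $P=p+q$, $G=p-q$ and $\mathcal A=-\Delta-V_e+A_+$ satisfy, in $E$,
\begin{equation}\label{system}
\mathcal AP_o\ge A_-G_e,\qquad\mathcal AG_e\ge A_-P_o+V_oG_o,\qquad\mathcal AG_o\ge V_oG_e .
\end{equation}
Let $n_1,n_2,n_3$ be the negative parts of $P_o,G_e,G_o$ in $E$. Define $\tilde p,\tilde q$ by requiring that $\tilde p+\tilde q$ have even and odd parts $0,n_1$, and that $\tilde p-\tilde q$ have even and odd parts $n_2,n_3$. Test \eqref{system} with $\eta^2n_1,\eta^2n_2,\eta^2n_3$, for radial $\eta$, and add. We get
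\begin{multline}\label{test}
\int_{\R^n}|\nabla(\eta\tilde p)|^2+|\nabla(\eta\tilde q)|^2-V\eta^2(\tilde p^2+\tilde q^2)+a\eta^2\Big(\frac{\tilde p^2}{s^2}+\frac{\tilde q^2}{t^2}\Big)\\
\le\int_{\R^n}|\nabla\eta|^2(\tilde p^2+\tilde q^2).
\end{multline}
The axes $\{st=0\}$ cause no difficulty, because $s^{-2}$ and $t^{-2}$ are locally integrable.

Let $u\in\cK$. The multiplier $3-3u^2$ has nonnegative even part, and its odd part $-6u_eu_o$ is nonnegative in $E$. So $3u-u^3$ satisfies all the sign conditions defining $\cK$. The maximum principle gives $(\cT u)_e\le0$, and $p,q\ge0$ for $\cT u$. Then \eqref{test} with $V=-2$ and $\eta=e^{-r}$ gives $\tilde p=\tilde q=0$. Thus $\cT u\in\cK$.

Now let $u\in\cM_b$. By Theorem \ref{T2}, $u$ and $\bar u$ are ordered, so we may assume $u_e\le0$. By \eqref{mono} and (F1), $p^-$ and $q^-$ decay exponentially. Testing \eqref{pq} with them and using $Q\ge0$ gives $p,q\ge0$, hence $p,q>0$ off the axes. Thus $u_o>0$ in $E$, and $V=1-3u^2$ has $V_o\ge0$ there.

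Apply the argument above to the pair $((1+\varepsilon)p,\,q)$, with $f_1=f_2=0$. The function $(1+\varepsilon)p-q$ is the derivative of $u$ in a direction transversal to $C$. By \eqref{mono}, $n_2$ decays exponentially. In $E$ we have $\Delta u_o+(1-u_o^2-3u_e^2)u_o=0$, and therefore
\[
\frac{(-\Delta-V_e)\sqrt{u_o}}{\sqrt{u_o}}\ge\frac52u_o^2-\frac12+\frac{|\nabla u_o|^2}{4u_o^2}\ge\frac14\quad\text{outside a ball.}
\]
The last inequality holds because $|\nabla u_o|^2-\frac12(1-u_o^2)^2\to0$, while $\frac52X-\frac12+\frac{(1-X)^2}{8X}>\frac13$ for $X>0$. So $-\Delta-V_e$ is coercive on functions in $E$ which vanish on $C$ and in this ball. Test the first and third inequalities of \eqref{system} with $\eta^2n_1$ and $\eta^2n_3$, where $\eta$ vanishes in the ball and equals $e^{-\delta r}$ outside a larger one. Letting $\delta\to0$ shows that $n_1,n_3\in L^2$. Now \eqref{test} with standard cutoffs, together with $Q\ge0$, gives $\tilde p=\tilde q=0$. Finally let $\varepsilon\to0$.
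\end{proof}

\subsection{A Hardy inequality and uniqueness}

\begin{proposition}\label{hardy}
There is $m_0\ge5$ such that, for $m\ge m_0$, every solution $u\in\cK$ with $p,q\not\equiv0$ satisfies
\[
Q(\phi)=\int|\nabla\phi|^2-(1-3u^2)\phi^2\ge\int\frac{\phi^2}{r^2}\qquad\text{for all }\phi\in H^1(\R^{2m}).
\]
\end{proposition}

\begin{proof}
By the strong maximum principle, $p,q>0$ off the axes and $u<0$ for $s<t$. By density we may assume that $\phi$ is smooth and compactly supported away from the axes. For any vector field $X$ which is $C^1$ on the support of $\phi$, completing the square gives
\begin{equation}\label{ric}
Q(\phi)\ge-\int\cD(X)\phi^2,\qquad \cD(X)=\dv X+|X|^2+1-3u^2 .
\end{equation}
Put $\varrho=t/s$. We use two fields, on overlapping sectors.

\emph{The sector $\varrho>1$.} Let $X_0=\nabla\log|u|-\frac{a-1}{2t}\nabla t$. Then
\begin{equation}\label{X0}
\cD(X_0)=-2u^2-\frac{(a-1)q}{t|u|}-\frac{(a-1)^2}{4t^2}\le-\frac{(a-1)^2}{4r^2}.
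\end{equation}

\emph{The sector $\varrho<3/2$.} Let $k>0$ be a function of $(s,t)$. Put $w=q/p$, $\zeta=-\log w$ and $\mu=1/(1+kw)$. In the $s$-$t$ plane, define
\[
X_1=\mu\nabla\log p+(1-\mu)\nabla\log q+Z,\qquad Z=(Z_1,Z_2)=\mu^2(k_s-wk_t)\,(w,1).
\]
The field $Z$ is tangent to the level sets of $u$. From $pZ_1=qZ_2$ and $p_t=-q_s$ we obtain
\[
Z\cdot\nabla\log p=Z_1\zeta_s,\qquad Z\cdot\nabla\log q=-Z_2\zeta_t .
\]
Also $\nabla\mu=\mu(1-\mu)\nabla\zeta-w\mu^2\nabla k$. Hence, by \eqref{pq}, the terms of $\cD(X_1)$ which are quadratic in $\nabla\zeta$ cancel. Regard $Z$ as a function of $(s,t,w)$. The coefficients of $\zeta_s$ and $\zeta_t$ are
\[
-w\mu^2k_s-w\partial_wZ_1+2\mu Z_1\qquad\text{and}\qquad-w\mu^2k_t-w\partial_wZ_2-2(1-\mu)Z_2 ,
\]
and both vanish identically. What remains is
\[
\cD(X_1)=a\Big(\frac\mu{s^2}+\frac{1-\mu}{t^2}+\frac{Z_1}s+\frac{Z_2}t\Big)+\partial_sZ_1+\partial_tZ_2+|Z|^2,
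\]
with the derivatives taken at fixed $w$.

Take $k=k(\varrho)$, so that $Z=-s^{-1}\mu^2k'(\varrho+w)(w,1)$. Then
\[
s^2\cD(X_1)=-a\mu^2\mathcal G+\mathcal R,
\]
where $\mathcal R=s^2(\partial_sZ_1+\partial_tZ_2+|Z|^2)$ and
\[
\mathcal G=(k'-1)+w(1+\varrho^{-2})(\varrho k'-k)+w^2(k'-k^2/\varrho^2).
\]
We choose $k=\varrho/B$ with $B=1-\frac14\varrho-\frac14\varrho^2$. On $[0,\frac32]$ we have $\frac1{16}\le B\le1$ and
\[
k'=\frac{1+\varrho^2/4}{B^2},\qquad\varrho k'-k=\frac{\varrho^2(1+2\varrho)}{4B^2},\qquad k'-\frac{k^2}{\varrho^2}=\frac{\varrho^2}{4B^2}.
\]
Hence $\mathcal G\ge\frac12\varrho+\frac14w+\frac14\varrho^2w^2$.

The function $\mathcal R(\varrho,w)$ does not depend on $a$. It is smooth on $[0,\frac32]\times[0,\infty)$, and $\mathcal R(0,0)=-k'(0)=-1$. It is bounded for $1\le\varrho\le\frac32$, uniformly in $w$, because $Z$ and its derivatives at fixed $w$ stay bounded as $w\to\infty$. In the following estimates $c$ and $C$ are absolute constants.

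For $\varrho\le1$, \eqref{signs} gives $w\le1$, so $\mu\ge\frac13$. For large $a$,
\begin{equation}\label{X1}
s^2\cD(X_1)\le-\tfrac a{36}(\varrho+w)-1+C(\varrho+w)\le-1 .
\end{equation}
For $1\le\varrho\le\frac32$ we have $\mathcal G\ge\frac14(1+w^2)$, and therefore, for all $w$,
\begin{equation}\label{X2}
s^2\cD(X_1)\le-ca+C .
\end{equation}

\emph{Gluing.} Fix a smooth function $\vartheta(\varrho)$ equal to $0$ for $\varrho\le1.1$ and to $\pi/2$ for $\varrho\ge1.4$. Then
\[
Q(\phi)=Q(\phi\cos\vartheta)+Q(\phi\sin\vartheta)-\int|\nabla\vartheta|^2\phi^2 .
\]
Apply \eqref{ric} with $X_1$ to the first term and with $X_0$ to the second. We have $|\nabla\vartheta|^2\le C/r^2$. On its support, \eqref{X0} and \eqref{X2} both give a gain of at least $ca/r^2$ for large $a$. Together with \eqref{X1}, this proves the inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Suppose $v_1<v_2$ both belong to $\cM_b$. By Proposition \ref{diff}, $v_2-v_1\le C_\gamma r^{-\gamma}e^{-c|z|}$ for all $\gamma<\beta$. Since $m\ge5$, we have $\beta>\frac{n-1}2$. Hence
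\begin{equation}\label{gap}
v_2-v_1\in L^2(\R^n),\qquad r^2(v_2-v_1)\to0\ \text{ at infinity}.
\end{equation}
We use a connectedness argument for monotone iterations, in the spirit of \cite{Mat}. Fix $\Lambda$ larger than the Lipschitz constant of $\cT u$ for every $|u|\le1$. Let $\mathcal X$ be the set of $\Lambda$-Lipschitz functions $u$ such that $v_1\le u\le v_2$ and either $u\in\cK$ or $\bar u\in\cK$. By Lemma \ref{cone}, $\mathcal X$ contains $v_1,v_2$ and is preserved by $\cT$. By \eqref{gap}, it is compact for the $L^2$ distance.

The set $\mathcal X$ is the union of two convex sets. If $v_1$ and $v_2$ lie in the same one, we replace $\mathcal X$ by that set. Otherwise, since $\bar v_2<\bar v_1$, we must have $v_1,\bar v_2\in\cK$. Let $v$ be the larger of these two ordered functions. Then $v_1\le v\le\bar v\le v_2$, and $v_o=\frac12(v+\bar v)$ belongs to both convex sets. In either case $\mathcal X$ is connected. So $\mathcal Y=\cT\mathcal X$ is a compact connected subset of $v_1+H^1(\R^n)$, preserved by $\cT$.

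The relative energy
\[
\mathcal I(u)=\int\tfrac12|\nabla(u-v_1)|^2+W(u)-W(v_1)-W'(v_1)(u-v_1)
\]
is continuous on $\mathcal Y$. Since $3u-u^3$ is increasing on $[-1,1]$,
\begin{equation}\label{lyap}
\mathcal I(\cT u)\le\mathcal I(u)-\tfrac12\|\cT u-u\|_{H^1}^2 .
\end{equation}

Let $v\in\mathcal Y$ be a fixed point of $\cT$. Proposition \ref{hardy} applies to $v$ or to $\bar v$, so the form $Q$ of $v$ satisfies the Hardy inequality. If $u=v+\phi\in\mathcal Y$ is close to $v$, then $\sup r^2|\phi|$ is small by \eqref{gap}. Hence
\[
\mathcal I(u)-\mathcal I(v)=\tfrac12Q(\phi)+\int\big(v\phi^3+\tfrac14\phi^4\big)\ge\tfrac14\int\phi^2/r^2 .
\]
If $u$ is also a fixed point, then $Q(\phi)=-\int(3v\phi^3+\phi^4)$, which forces $\phi=0$. So $\cT$ has finitely many fixed points in $\mathcal Y$, and each is a strict local minimum of $\mathcal I$.

By \eqref{lyap} and compactness, every orbit converges to one of these fixed points, and each of them attracts a neighborhood in $\mathcal Y$. Their basins are thus disjoint open sets covering $\mathcal Y$. As $\mathcal Y$ is connected, there is only one fixed point. This contradicts $v_1\ne v_2$, and so $\cM_b=\{u_b\}$.

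By the ordering, a one-sided limit of $u_{b'}$ as $b'\to b$ is an invariant global minimizer in $\cM_b$. Hence $b\mapsto u_b$ is continuous. The limit as $b\to+\infty$ is an invariant global minimizer above every $u_b$. If it were not the constant $1$, its blow-downs would be nontrivial invariant minimizing cones containing $E$, hence equal to $E$. By Theorem \ref{T2} it would then be a translate of some $u_b$, and by invariance equal to $u_b$, which is impossible. The case $b\to-\infty$ is the same. The last assertion follows from Theorem \ref{T2}.
\end{proof}

\end{document}
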